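\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\conj}{\mathrm{conj}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\begin{document}
\title[First Betti number of real quintics]
{The first Betti number of surfaces of degree 5 in $\R P^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The maximal first Betti number of a nonsingular surface of degree 5
in $\R P^3$ was known to be either 45 or 47.
We prove that it is 45.
Thus Viro's conjecture $b_1\le h^{1,1}$, which fails in degree 6,
holds in degree 5.

The new restriction is that a quintic of Euler characteristic $-43$
is connected.
For a disconnected one, projection from a point inside a component
would produce a projective plane in the quotient by complex conjugation
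whose normal Euler number is too large for its homology class.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a real homogeneous polynomial of degree 5 in four variables.
It defines a real surface and its complexification,
\begin{gather*}
\R X=\{[x_0:x_1:x_2:x_3]\in\R P^3\ |\ f(x_0,x_1,x_2,x_3)=0\},\\
\C X=\{[x_0:x_1:x_2:x_3]\in\C P^3\ |\ f(x_0,x_1,x_2,x_3)=0\}.
\end{gather*}
Throughout the paper $\C X$ is nonsingular, and $\R X$ is then called
a {\em nonsingular quintic}.

The topology of $\C X$ does not depend on $f$.
This surface is simply connected, and
$$\chi(\C X)=55,\qquad \sigma(\C X)=-35,\qquad h^{1,1}(\C X)=45.$$
The topology of $\R X$ does depend on $f$.
A basic question in Hilbert's 16th problem for surfaces is how large
the Betti numbers $b_i(\R X)=\dim H_i(\R X;\Z_2)$ can be in a given degree.
The answer is known up to degree 4 (see \cite{DK}).
In degree 5 the classical inequalities and congruences give
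$b_0\le 25$ and $b_1\le 47$.

Viro \cite{V} conjectured that $b_1\le h^{1,1}$ for every nonsingular real
projective surface with simply connected complexification.
Itenberg \cite{I} disproved this for double planes.
For surfaces of degree 6 in $\R P^3$, where $h^{1,1}=86$, counterexamples
were found by Bihan \cite{B2} and Renaudineau \cite{Re}.
In degree 5, Kharlamov \cite{Kh} constructed a surface with $b_1=45$.
Bihan \cite{B1} constructed a real surface with $b_1=47$ which
can be deformed to a quintic as a complex surface, but is not itself a quintic.
Whether a quintic with $b_1=47$ exists has remained open;
see \cite{O2} and the introduction of \cite{RS}.

We prove that there is no such quintic.
So the maximal value of $b_1$ is 45, and 6 is the least degree
in which Viro's conjecture fails in $\R P^3$.
The maximal value of $b_0$, which is 23, 24 or 25 (see \cite{IK}, \cite{O2}),
is not considered here.

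Bihan's example shows that a proof has to use more than the
deformation class of $\C X$.
We use the embedding through the Bezout theorem.
A real line through a point inside a two-sided component of $\R X$
contains at most one pair of imaginary points of $\C X$.
These pairs, together with a part of $\R X$, form a projective plane
embedded in the quotient $\C X/\conj$ by complex conjugation.
We compute its normal Euler number and its homology class,
and then pass to the double covering branched along it.

Several ingredients come from the study of real curves.
Closed surfaces glued from a real and an imaginary piece go back to
Arnold \cite{A}.
Mikhalkin \cite{Mi2} used them in definite quotients of cubic surfaces,
and in \cite{Mi1} he studied unions of real components
which are characteristic in the quotient.
The imaginary points on the lines of a real pencil were exploited
by Fiedler \cite{Fi} and Orevkov \cite{O1},
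and non-algebraic coverings by Rokhlin \cite{R}.
The final signature estimate is that of Massey \cite{M1}.

\section{Quintics with large first Betti number}

\subsection{Notations}
\label{not}
The surface $\R X$ represents the nonzero element of $H_2(\R P^3;\Z_2)$,
and two surfaces in this class always intersect.
Hence exactly one component of $\R X$ is not homologous to zero.
We denote it by $N$.
Every other component $F$ divides $\R P^3$ into two parts.
It is therefore two-sided and orientable.
The part which does not contain $N$ is called the {\em interior} of $F$.

For a closed oriented 4-manifold $W$ we denote by $b_+(W)$ and $b_-(W)$
the inertia indices of its intersection form.
If $S\subset W$ is a smooth closed surface, possibly non-orientable,
then $e_W(S)$ is its {\em normal Euler number}, the algebraic number of zeros
of a generic normal vector field.
For orientable $S$ it is the self-intersection number.

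We put
$$Y=\C X/\conj$$
and regard $\R X$ also as a subset of $Y$.
To make $Y$ a smooth manifold one identifies a neighborhood of $\R X$
in $\C X$ equivariantly with the normal bundle and applies the squaring map
in the fibers.
The resulting structure is unique up to isotopy.
Note that a normal line to $\R X$ in $\C X$ becomes a normal ray in $Y$.
The projection $\C X\to Y$ is a double covering branched along $\R X$,
and $Y$ gets its orientation from $\C X$.

\subsection{Classification}
The Petrovsky--Oleinik inequality states that $\chi(\R X)\ge -43$.
Our first theorem concerns the case of equality.

\begin{theorem}
\label{conn}
A nonsingular quintic in $\R P^3$ of Euler characteristic $-43$ is connected.
\end{theorem}

\begin{theorem}
\label{main}
The first Betti number of a nonsingular quintic in $\R P^3$
is one of the numbers
$$1,\ 3,\ 5,\ \dots,\ 43,\ 45.$$
All these numbers occur.
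In particular, $b_1(\R X)\le h^{1,1}(\C X)$, and this bound is sharp.
\end{theorem}

\section{Auxiliary lemmas}

\subsection{Double coverings}
Let $W$ be a closed oriented simply connected 4-manifold.
A smooth closed surface $S\subset W$ is the branch locus of a double covering
$Z\to W$ if and only if $[S]=0$ in $H_2(W;\Z_2)$.
In this case
\begin{equation}
\label{cover}
\chi(Z)=2\chi(W)-\chi(S),\qquad
\sigma(Z)=2\sigma(W)-\tfrac12e_W(S).
\end{equation}
The second equality is the $G$-signature theorem for an involution
\cite[\S6]{AS}.
It does not require $S$ to be orientable.

\begin{lemma}[cf. \cite{M1}]
\label{massey}
If $S\subset W$ is diffeomorphic to $\R P^2$ and $[S]=0$ in $H_2(W;\Z_2)$,
then $e_W(S)\le 4b_+(W)+2$.
\end{lemma}

\begin{proof}
The Smith exact sequence of the covering, with coefficients in $\Z_2$, contains
$$H_2(W,S)\to H_1(W,S)\oplus H_1(S)\to H_1(Z)\to H_1(W,S).$$
Since $H_1(W)=0$ and $S$ is connected, $H_1(W,S)$ vanishes and
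the boundary map $H_2(W,S)\to H_1(S)$ is onto.
Hence $H_1(Z;\Z_2)=0$.
Now \eqref{cover} gives $b_2(Z)=2b_2(W)+1$ and
$$b_+(Z)=2b_+(W)+\tfrac12-\tfrac14e_W(S).$$
The map $H^2(W;\R)\to H^2(Z;\R)$ multiplies the intersection form by 2.
So $b_+(Z)\ge b_+(W)$, which is the required inequality.
\end{proof}

The next lemma collects standard properties of the quotient.

\begin{lemma}
\label{quot}
The manifold $Y$ is simply connected, and
$$b_+(Y)=4,\qquad b_-(Y)=\tfrac12(43+\chi(\R X)).$$
Every component $F$ of $\R X$ has $e_Y(F)=-2\chi(F)$.
A union of components of $\R X$ is zero in $H_2(Y;\Z_2)$
if and only if it is empty or equal to $\R X$.
\end{lemma}

\begin{proof}
A loop in $Y$ based at a real point lifts to a loop in $\C X$,
so $Y$ is simply connected.
If $v_1,v_2$ is a basis of a tangent plane to $\R X$, then
$v_1,v_2,iv_1,iv_2$ is a negative basis of the tangent space to $\C X$.
Therefore multiplication by $i$ turns a zero of index $j$ of a tangent field
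into a zero of index $-j$ of a normal field in $\C X$.
Passing to $Y$ doubles this index.
Hence $e_Y(F)=-2\chi(F)$, and \eqref{cover} gives
$$\chi(Y)=\tfrac12(55+\chi(\R X)),\qquad
\sigma(Y)=-\tfrac12(35+\chi(\R X)).$$
The values of $b_\pm(Y)$ follow.

The surface $\R X$ is a branch locus, so it is zero in $H_2(Y;\Z_2)$.
Let $U$ be any union of components with $[U]=0$.
Linking with $U$ defines a homomorphism
$\lambda:\pi_1(Y\setminus\R X)\to\Z_2$.
It equals 1 on the meridians of $U$ and 0 on those of the other components.
Since $\C X$ is simply connected, the subgroup $\pi_1(\C X\setminus\R X)$
of index 2 is generated by conjugates of the squares of the meridians.
So $\lambda$ vanishes on this subgroup and is constant on its complement.
The complement contains all the meridians.
Thus $U$ is empty or equal to $\R X$.
\end{proof}

\subsection{Projection from an interior point}
In the rest of this section we suppose that $\R X$ has exactly two components,
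$$\R X=N\sqcup F.$$
For a point $p$ let $f_p=\sum p_j\,\partial f/\partial x_j$ be the polar of $f$.
The polars form a linear system without base points on $\C X$.
By the Bertini theorem we can choose a real point $p$ in the interior of $F$
so that $f_p$ vanishes on $\C X$ transversely, along a nonsingular curve $\C D$.
Its real part is denoted by $\R D$.

Choose coordinates so that $p=[0:0:0:1]$, and normalize $f$ to be monic in $x_3$.
Then $f_p=\partial f/\partial x_3$.
The projection
$$\pi:\C X\to\C P^2,\qquad [x_0:x_1:x_2:x_3]\mapsto[x_0:x_1:x_2],$$
has degree 5 and is ramified along $\C D$.
For $\xi\in\R^3\setminus\{0\}$ we identify the points of $\pi^{-1}([\xi])$
with the roots of the monic polynomial $t\mapsto f(\xi,t)$.

Since $f_p$ has even degree, its sign at a point of $\R P^3$ is well defined.
Put
$$T=\{x\in F\ |\ f_p(x)\le 0\}\cup\{x\in N\ |\ f_p(x)\ge 0\}.$$
This is a compact surface with boundary $\R D$.

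\begin{lemma}
\label{lines}
List the real roots of $f(\xi,t)$ in increasing order, with multiplicities,
and replace each root by the component containing it.
The result is one of the words
$$FNF,\qquad F\underline{F}FNF,\qquad FN\underline{N}NF,\qquad
FNF\underline{F}F.$$
In the first case no root belongs to $T$, and there is one pair of
simple imaginary roots.
In the other cases exactly one root belongs to $T$,
namely the one in the underlined position.
\end{lemma}

\begin{proof}
Count intersections with multiplicities.
The real line $t\mapsto[\xi:t]$ starts and ends at $p$,
and it meets $N$ an odd number of times.
The points of $N$ are outside the interior of $F$.
So the line meets $F$ an odd number of times on either side of each such point.
There are at most five real roots, and this leaves only the four words.

At a simple root in position $k$ the derivative $f_p$ has sign $(-1)^{k-1}$.
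Thus a simple root belongs to $T$ if and only if it is an $F$ in an even position
or an $N$ in an odd position.
These are the underlined positions.
A multiple real root lies in $\R D\subset T$.
It occupies consecutive positions with the same letter,
and one of them is underlined.
\end{proof}

In particular, every point of $\R D$ is a double or a triple root.
We call the triple roots {\em cusps}.
Let $K$ be the line field $\ker d(\pi|_{\R X})$ along $\R D$, and let
$$M=\text{the closure of }\ \pi^{-1}(\R P^2)\setminus\R X\ \text{ in }\C X.$$

Recall that a point of a smooth surface in a complex surface is called
{\em complex} if the tangent plane at it is a complex line.
If in holomorphic coordinates the surface is given by
$$w=|z|^2+\gamma(z^2+\bar z^2)+O(|z|^3),\qquad \gamma>\tfrac12,$$
then the origin is a {\em hyperbolic} complex point.

\begin{lemma}
\label{local}
\begin{itemize}
\item[(a)] The set $M$ is a smooth closed surface and $M\cap\R X=\R D$.
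Its tangent plane at $x\in\R D$ is spanned by $iK_x$ and the tangent line
to $\R D$.
\item[(b)] There are finitely many cusps.
They are exactly the points where $K$ is tangent to $\R D$.
At each of them $K$ has a simple tangency with $\R D$ from the outside of $T$.
\item[(c)] The complex points of $M$ are exactly the cusps,
and they are hyperbolic.
\end{itemize}
\end{lemma}

\begin{proof}
At an imaginary point of $M$ the map $\pi$ is locally biholomorphic,
by Lemma \ref{lines}.
It identifies $M$ locally with $\R P^2$.
So such a point is smooth and not complex.

Let $x\in\R D$.
Take real affine coordinates $(u,v,z)$ centered at $x$ with $\pi(u,v,z)=(u,v)$.
Since $\partial f/\partial z$ vanishes at $x$, we may assume that
$\partial f/\partial v$ does not.
Then $\C X$ is locally a graph $v=g(u,z)$, where $g$ is a convergent series
with real coefficients, and we use $(u,z)$ as coordinates on $\C X$.
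On $\C X$ the functions $f_p$ and $g_z$ differ by an invertible factor.
Hence $\C D$ is given by $g_z=0$, and $g_{zz}$, $g_{zu}$ do not both vanish at $x$.
The line field $K$ is spanned by $\partial/\partial z$.
The multiplicity of the root $x$ is the order of vanishing of $g(0,z)$.

Write $z=r+is$.
The point $(u,z)$ is mapped to $\R P^2$ if and only if $u$ is real and
$\im g(u,z)=0$.
For real $u$ we have
$$\im g(u,r+is)=s\,h(u,r,s^2),\qquad h(u,r,0)=g_z(u,r),$$
with $h$ analytic.
One of the derivatives $h_u$, $h_r$ is nonzero at the origin.
So $h(u,r,s^2)=0$ is a smooth surface on which $s$ is one of the local coordinates.
This surface is the closure of its part with $s\ne0$,
and therefore it coincides with $M$.
It meets $s=0$ along $\R D$, and it is tangent to $\partial/\partial s$ there.
This proves (a).

If $x$ is a double root, then $g_{zz}\ne0$ and $K_x$ is not tangent to $\R D$.
By (a) the tangent plane to $M$ contains $iK_x$ but not $K_x$.
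So $x$ is not a complex point.

If $x$ is a cusp, then $g_{zz}=0$, while $g_{zzz}$ and $g_{zu}$ are nonzero at $x$.
After multiplying $u$ and $v$ by real constants we have
$$g(u,z)=g(u,0)+uz+z^3+\cdots,$$
where each omitted term is divisible by $u^2z$, $uz^2$ or $z^4$.
Then $\R D$ is the curve $u=-3r^2+O(r^3)$, and $x$ is an isolated cusp.
For small $u<0$ the point $(u,g(u,0))$ has three real preimages near $x$,
with $r=0$ and $r\approx\pm\sqrt{-u}$.
By Lemma \ref{lines} the middle one lies in $T$.
Hence $T$ is the region $u\le-3r^2+O(r^3)$,
and the line $u=0$ touches it from the outside.
This proves (b).
Finally, $\im z^3/\im z=|z|^2+z^2+\bar z^2$, so the equation of $M$ is
$$-u=|z|^2+z^2+\bar z^2+O(|z|^3).$$
This proves (c).
\end{proof}

We now define
$$\Phi=T\cup M/\conj\ \subset\ Y.$$
The projection $\pi$ induces a continuous map $\Phi\to\R P^2$.
Over a point with word $FNF$ there is exactly one point of $\Phi$,
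given by the imaginary pair.
Over any other point there is again exactly one, the underlined root.
Since $\Phi$ is compact, {\em $\Phi$ is homeomorphic to $\R P^2$}.

The two parts of $\Phi$ have common boundary $\R D$.
To describe them near $\R D$, take a $\conj$-invariant metric on $\C X$
in which $M$ is totally geodesic, and define the smooth structure of $Y$
using the exponential map of this metric.
Let $n$ be the unit field along $\R D$ which is tangent to $\R X$,
normal to $\R D$ and points into $T$.
Let $\kappa$ be the unit normal field to $\R X$ in $Y$ along $\R D$
which corresponds to the line field $iK$.
By Lemma \ref{local}(a), near $\R D$ the surface $T$ is swept out by rays
in direction $n$, and $M/\conj$ by rays in direction $\kappa$.
We round this corner in the planes spanned by $n$ and $\kappa$.
The result is a smooth embedded projective plane, which we still denote by $\Phi$.

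\subsection{The normal Euler number of $\Phi$}
We need Lai's formula \cite{L} (see \cite{Fo} for the non-orientable case).
It implies that if a closed surface $S$ in a complex surface $V$ has $c$
complex points, all of them hyperbolic, then
\begin{equation}
\label{lai}
\chi(S)+e_V(S)=-c.
\end{equation}

\begin{lemma}
\label{euler}
$e_Y(\Phi)=\tfrac12(1-\chi(\R X))$.
\end{lemma}

\begin{proof}
Let $c$ be the number of cusps.
By Lemma \ref{lines}, $\pi$ embeds $T$ in $\R P^2$.
The number of real preimages of a point is 3 outside $\pi(T)$,
5 in the interior of $\pi(T)$, 3 at the images of the cusps,
and 4 at the other points of $\pi(\R D)$.
Additivity of the Euler characteristic gives
\begin{equation}
\label{chi}
\chi(\R X)=3+2\chi(T)-c.
\end{equation}

The field $n+\kappa$ is transverse to $\Phi$ along the rounded corner.
Modulo tangent vectors it equals $\kappa$ on the side of $T$
and $n$ on the side of $M/\conj$.
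Therefore $e_Y(\Phi)=e_1+e_2$,
where $e_1$ is the algebraic number of zeros of a normal field on $T$
extending $\kappa$, and $e_2$ is that of a normal field on $M/\conj$
extending $n$.

To find $e_1$, extend $K$ to a tangent line field on $T$ with isolated
singular points.
Their indices lie in $\frac12\Z$.
By the Poincar\'e index formula the sum of the indices is $\chi(T)$,
plus half the number of inner tangencies with the boundary,
minus half the number of outer ones.
By Lemma \ref{local}(b) this sum is $\chi(T)-\frac c2$.
Multiplying the line field by $i$ and passing to $Y$ we get a field of
normal rays extending $\kappa$.
As in the proof of Lemma \ref{quot}, each index is multiplied by $-2$.
Using \eqref{chi} we obtain
$$e_1=-2\chi(T)+c=3-\chi(\R X).$$

To find $e_2$, lift the normal field from $M/\conj$ to $M$.
Since $n$ is not tangent to $M$, we get a $\conj$-invariant normal field
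on the closed surface $M\subset\C X$ without zeros near $\R D$.
Each zero downstairs gives two zeros upstairs.
They have the same index, because $\conj$ preserves the orientation of $\C X$.
Thus $2e_2=e_{\C X}(M)$.
From $\chi(\Phi)=1$ and $\chi(\R D)=0$ we get
$\chi(M)=2\chi(M/\conj)=2-2\chi(T)$.
Now Lemma \ref{local}(c), \eqref{lai} and \eqref{chi} give
$$2e_2=-\chi(M)-c=2\chi(T)-2-c=\chi(\R X)-5.$$
Hence $e_1+e_2=\frac12(1-\chi(\R X))$.
\end{proof}

\subsection{The homology class of $\Phi$}

\begin{lemma}
\label{w2}
The class $[\Phi]+[N]\in H_2(Y;\Z_2)$ is Poincar\'e dual to $w_2(Y)$.
\end{lemma}

\begin{proof}
Consider the two-dimensional polyhedron
$$\Sigma=\R X\cup M/\conj\cup\C D/\conj\ \subset\ Y.$$
Any two of its three parts meet exactly in $\R D$.
For the last two parts this holds because the imaginary roots
in Lemma \ref{lines} are simple.
We call the components of $\Sigma\setminus\R D$ {\em faces}
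and use chains with coefficients in $\Z_2$.

We use two standard consequences of the duality
$H^2(Y,Y\setminus\Sigma;\Z_2)\cong H_2(\Sigma;\Z_2)$.
Given a spin structure on $Y\setminus\Sigma$, the faces across which
it does not extend form a cycle dual to $w_2(Y)$.
Given a double covering of $Y\setminus\Sigma$, the faces along which
it is branched form a cycle homologous to zero in $Y$.
Both properties of a face can be tested near any one of its points.

{\em A spin structure.}
The quotient $\C P^2/\conj$ is the 4-sphere (\cite{Ku}, \cite{M2}).
The map
$$\bar\pi:Y\to\C P^2/\conj=S^4$$
induced by $\pi$ is a local diffeomorphism on $Y\setminus\Sigma$.
Pull back the spin structure of $S^4$ by this map.
There are three kinds of faces to consider.
\begin{itemize}
\item Near a point of $\R X\setminus\R D$ the map $\pi$ is biholomorphic
and commutes with $\conj$.
So it identifies the two quotients locally, and the spin structure extends.
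\item Near an imaginary point of $M$ both $\C X\to Y$ and $\pi$ are
local diffeomorphisms, while $\C P^2\to S^4$ is branched along $\R P^2$.
So $\bar\pi$ is locally a double covering branched along $M/\conj$.
\item Near a generic point of $\C D$ and near its image
both quotient maps are local diffeomorphisms.
The map $\pi$ has ramification index 2 there, as its ramification divisor
is reduced.
So $\bar\pi$ is locally a double covering branched along $\C D/\conj$.
\end{itemize}
The differential of $(z,w)\mapsto(z^2,w)$ along a meridian of $z=0$
represents the nonzero element of $\pi_1(GL_4^+(\R))$.
Hence in the last two cases the spin structure does not extend.
We conclude that
\begin{equation}
\label{first}
M/\conj+\C D/\conj\quad\text{is dual to }w_2(Y).
\end{equation}

{\em A double covering.}
Let $\widehat X\to\C X$ be the double covering given by $w^2=f_p(x)$
in the total space of $\mathcal O_{\C X}(2)$.
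It is branched along $\C D$ and carries the involution
$(x,w)\mapsto(\bar x,\bar w)$.
The quotient of $\widehat X$ by this involution maps to $Y$.
This map is an unbranched double covering outside $\R X\cup\C D/\conj$,
and it is branched along $\C D/\conj$.

Near a real point with $f_p>0$ the involution preserves each of the two sheets
of $\widehat X$, so there is no branching.
Near a real point with $f_p<0$ it exchanges the sheets.
The covering is then locally isomorphic to $\C X\to Y$, so it is branched.
The faces of $\R X$ on which $f_p<0$ are those in $F\cap T$
and those in $N\setminus T$.
Their sum is the chain $T+N$.
Therefore
\begin{equation}
\label{second}
\C D/\conj+T+N\quad\text{is homologous to zero in }Y.
\end{equation}
The sum of the cycles \eqref{first} and \eqref{second} is $\Phi+N$.
\end{proof}

\section{Proof of Theorem 1}
Suppose that $\chi(\R X)=-43$ and that $\R X$ is not connected.
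By Lemma \ref{quot} the intersection form of $Y$ is positive definite of rank 4.
Being unimodular, it has an orthonormal basis (see \cite[Chapter II]{MH}).

Let $F$ be a component of $\R X$ other than $N$.
Orient it, and let $a_1,\dots,a_4$ be the coordinates of $[F]\in H_2(Y;\Z)$
in this basis.
Since $\chi(F)$ is even,
$$a_1^2+a_2^2+a_3^2+a_4^2=-2\chi(F)\equiv0\pmod4.$$
So the numbers $a_j$ are all even or all odd.
By Lemma \ref{quot} the surface $F$ is not zero in $H_2(Y;\Z_2)$.
Hence they are all odd, that is, $F$ is dual to $w_2(Y)$.

This applies to every component other than $N$.
If there were two of them, their union would be zero in $H_2(Y;\Z_2)$,
contrary to Lemma \ref{quot}.
Thus $\R X=N\sqcup F$.
Since $[N]+[F]=0$, the component $N$ is also dual to $w_2(Y)$.

We can now form the projective plane $\Phi\subset Y$.
By Lemma \ref{w2} it is zero in $H_2(Y;\Z_2)$.
Lemmas \ref{massey} and \ref{quot} then give
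$$e_Y(\Phi)\le 4b_+(Y)+2=18.$$
But by Lemma \ref{euler}
$$e_Y(\Phi)=\tfrac12(1+43)=22.$$
This contradiction proves the theorem.\qed

\begin{rmk}
The last step shows more generally that $\chi(\R X)\ge-35$
whenever $\R X$ has two components and $N$ is dual to $w_2(Y)$.
\end{rmk}

\section{Proof of Theorem 2}

\subsection{Restrictions}
Write $b_0$, $b_1$ and $\chi=2b_0-b_1$ for the invariants of $\R X$.
By Lemma \ref{quot} the number $\chi$ is odd and $\chi\ge-43$.
In particular, $b_1$ is odd.
We also use the following classical restrictions (see \cite{DK}).
\begin{itemize}
\item The Smith--Thom inequality: $2b_0+b_1\le55$.
\item The Rokhlin congruence:
if $2b_0+b_1=55$, then $\chi\equiv-35\pmod{16}$.
\item The Kharlamov--Gudkov--Krakhnov congruence:
if $2b_0+b_1=53$, then $\chi\equiv-35\pm2\pmod{16}$.
\end{itemize}
If $b_1\ge47$, the inequalities $\chi\ge-43$ and $2b_0+b_1\le55$
leave four cases.
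Each of them is impossible.

\medskip
\begin{center}
\begin{tabular}{|c|c|c|l|}
\hline
$(b_0,b_1)$ & $2b_0+b_1$ & $\chi$ & excluded by\\
\hline
$(3,49)$ & 55 & $-43$ & the first congruence\\
$(4,47)$ & 55 & $-39$ & the first congruence\\
$(3,47)$ & 53 & $-41$ & the second congruence\\
$(2,47)$ & 51 & $-43$ & Theorem \ref{conn}\\
\hline
\end{tabular}
\end{center}
\medskip

\noindent Therefore $b_1\le45$.

\subsection{Constructions}
A nonsingular quintic with $b_1=45$ was constructed by Kharlamov \cite{Kh}
(see also \cite{O2}).
The quintic $x_0^5+x_1^5+x_2^5+x_3^5=0$ has $b_1=1$, since projection
from $[0:0:0:1]$ maps its real part homeomorphically onto $\R P^2$.

Join these two surfaces by a generic path in the space of real quintics.
The path contains finitely many singular surfaces,
each with a single nondegenerate real double point.
At each of them the real part undergoes one Morse surgery,
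which changes $b_1$ by 0 or $\pm2$.
Hence every odd number between 1 and 45 is the first Betti number
of a nonsingular quintic on this path.\qed

\end{document}
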